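\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{fact}[equation]{Fact}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^n}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Quantitative non-squeezing]{Quantitative non-squeezing --- the sharp exponent for Lipschitz and Sobolev embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much of a ball of radius $R>1$ in $\R^{2n}$, $n\ge 2$, an
$L$-Lipschitz symplectic embedding has to leave outside the unit symplectic
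cylinder: the least possible volume is of order $L^{-n}$. This finds the
exponent in the Lipschitz problem of Sackel, Song, Varolgunes and Zhu, who
placed the answer between $L^{-2}$ and $L^{-1}$ for $n=2$. We also prove that
Gromov's non-squeezing theorem passes to strong $W^{1,p}$-limits of symplectic
embeddings exactly when $p\ge n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about the cost of almost violating the non-squeezing theorem.
Given a large ball and a thin symplectic cylinder, we consider symplectic
embeddings of the ball which send all but a small part of it into the cylinder,
and we ask how large their derivatives must be. We find the exact order of
magnitude in every dimension $2n\ge4$.

The question arises from two classical results. Let $B(R)\subset\R^{2n}$ be the
open ball of radius $R$ and let $Z(r)=\{x_n^2+y_n^2<r^2\}$. For $R>1$, Gromov
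\cite{Gromov} proved that no symplectic embedding $\phi\colon B(R)\to\R^{2n}$
has its image in $Z(1)$. By a lemma of Katok \cite{Katok}, however, the part of
the ball which is sent outside $Z(1)$ can have arbitrarily small volume. A
measure-theoretic form of Gromov's theorem therefore needs a bound on the
complexity of $\phi$.

Following a suggestion of Guth, Sackel, Song, Varolgunes and Zhu \cite{SSVZ}
posed the \emph{Lipschitz problem}: how small can this volume be if $\phi$ is
$L$-Lipschitz? In dimension four they proved a lower bound of order $L^{-2}$
and an upper bound of order $L^{-1}$, and left the true order open. They also
asked how large a closed set must be deleted from the ball so that the rest
embeds into the cylinder. This second question is tied to the Lagrangian
barriers of Biran \cite{Biran}, and it has been pursued by Brendel and Schlenk
\cite{BS}, by Haim-Kislev, Hind and Ostrover \cite{HHO,HHO2} and by Opshtein and
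Schlenk \cite{OS}; see also \cite{GZ,Vicente}. In particular, in dimension four
it is enough to delete a two-dimensional set, for any $R$. This does not answer
the Lipschitz problem, where the map must be defined on the whole ball with a
bound on its derivative. To our knowledge the two bounds of \cite{SSVZ} have
not been improved.

To state the result, fix $n\ge2$. For open sets $U,W\subset\R^{2n}$ and a
symplectic embedding $\phi\colon U\to\R^{2n}$, we define the
\emph{exceptional set}
\[
E_W(\phi):=\{z\in U;\ \phi(z)\notin W\}.
\]
For $R>1$ and $L\ge1$ we put
\[
D(R,L):=\inf_\phi\ \vol E_{Z(1)}(\phi),
\]
where $\phi$ runs over the $L$-Lipschitz symplectic embeddings
$B(R)\to\R^{2n}$.

\begin{thm}\label{thm_main}
For every $n\ge2$ and $R>1$ there is a constant $C=C(n,R)$ such that
\[
\left(\frac{(R-1)^2}{648\,n}\right)^{n}L^{-n}\ \le\ D(R,L)\ \le\ C\,L^{-n}
\]
for all $L\ge1$.
\end{thm}

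Thus the lower bound of \cite{SSVZ} has the correct order in dimension four.
For $n\ge3$ both inequalities appear to be new.

Our strategy has parallels in the work of Hattori and Yamashita \cite{HY} on
spectral convergence in the geometric quantization of toric manifolds. They use
a Witten-type deformation, introduced in \cite{HY0}, to localize the spectral
data on the Bohr--Sommerfeld fibers. They also confine the failure of their
curvature estimate to a set of codimension two, which is harmless because its
Sobolev capacity vanishes. We use none of their theorems, but both
ideas have analogues in Hamiltonian dynamics. For the lower bound, the action spectrum
replaces the spectrum of the Laplacian. By subtracting a large potential from a
Hamiltonian, we localize its spectral invariant on an $n$-dimensional grid of
Bohr--Sommerfeld tori. For the upper bound, we confine the failure of squeezing,
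together with the blow-up of the derivative, to a neighborhood of finitely many
Lagrangian planes. These have codimension $n$, so that $p=n$ is the critical
exponent for their $W^{1,p}$-capacity.

The method gives a more precise statement, valid for convex domains. We write
$c$ for Viterbo's spectral capacity, recalled in Section~\ref{sec_prelim}. It
satisfies $c(B(r))=c(Z(r))=\pi r^2$.

\begin{thm}\label{thm_general}
For every $n\ge2$ there is a constant $\Lambda_n$ with the following property.
Let $U,W\subset\R^{2n}$ be nonempty convex open sets, with $U$ bounded.
\begin{enumerate}
\item If $c(W)<c(U)$, there is $\epsilon_0>0$ such that every symplectic
embedding $\phi\colon U\to\R^{2n}$ satisfies
\begin{equation}\label{eq_energy}
\int_{E_W(\phi)}|d\phi|^n\ \ge\ \epsilon_0 .
\end{equation}
For $U=B(R)$ and $W=Z(1)$ one can take $\epsilon_0=((R-1)^2/648n)^n$.
\item If $\vol W\ge\Lambda_n\vol U$, there are symplectic embeddings
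$\phi_\rho\colon U\to\R^{2n}$, $0<\rho\le1$, such that
\[
\vol E_W(\phi_\rho)\le C\rho^n,\qquad
\|d\phi_\rho\|_{L^p(U)}\le C_p\,\rho^{\,n/p-1}\quad(n<p\le\infty),
\]
with constants independent of $\rho$. As $\rho\to0$ they converge in
$W^{1,p}(U)$, for every $1\le p<n$, to a map with values in $W$ almost
everywhere.
\end{enumerate}
\end{thm}

Two obstacles have to be overcome.
\begin{enumerate}
\item[(a)] The lower bound of \cite{SSVZ} comes from holomorphic curves and
detects two dimensions of the exceptional set. We have to detect $n$ dimensions.
\item[(b)] Katok's construction cuts the ball along hypersurfaces and
sacrifices a wall of thickness about $1/L$ along each cut. This already has
volume of order $L^{-1}$.
\end{enumerate}
For (a) we apply the localization twice, in the source and in the target. It
follows that the image of any fine grid meets any other fine grid outside $W$
(Proposition~\ref{prop_intersect}), and integral geometry turns this into
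\eqref{eq_energy}. For (b) we still slide the two sides of each wall past each
other, but we choose a generating Hamiltonian which is small on almost all of
the wall (Proposition~\ref{prop_squeeze}). The walls then go into the cylinder
too, apart from thin holes.

Several ingredients have antecedents. Products of planar grids, the smallness of
their complements and their rigidity were studied in dimension four in
\cite{OS}. The principle that a set is rigid when its complement is made of
Poisson commuting displaceable pieces underlies the stems of Entov and
Polterovich \cite{EnP}. Integral geometry was used to compare capacities with
$n$-dimensional volume by Viterbo \cite{Vit00}. Our squeezing map is a
Hamiltonian suspension, as in the symplectic folding of Lalonde and McDuff
\cite{LM}, and its Hamiltonian is made small by a variant of the commutator
trick of Hofer geometry \cite{ElP}. Cotangent lifts in one variable are a
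standard way to widen a gap, used for instance in \cite{SSVZ}.

Section~\ref{sec_prelim} collects the results that we quote, and
Section~\ref{sec_settings} introduces grids and perforated boxes. The
localization is proved in Section~\ref{sec_loc} and the inequality
\eqref{eq_energy} in Section~\ref{sec_lower}. Section~\ref{sec_model} contains
the construction on a model box. In Section~\ref{sec_upper} we finish the proofs
of both theorems and find the critical Sobolev exponent for non-squeezing
(Theorem~\ref{thm_sobolev}).

\medskip
\noindent\textbf{Notations.}
\begin{itemize}
\item The coordinates on $\R^{2n}$ are $(x,y)$, with $z_j=(x_j,y_j)\in\R^2$ and
$\omega=\sum_j dx_j\wedge dy_j$. A Hamiltonian $H$ generates the flow
$\dot x=\partial_yH$, $\dot y=-\partial_xH$. Symplectic embeddings are smooth.
\item $|d\phi|$ is the operator norm, $\vol$ is the Lebesgue measure, $\Hn$ is
the $n$-dimensional Hausdorff measure, and $\bar B(r)$ is the closure of $B(r)$.
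\end{itemize}

\section{Preliminaries}\label{sec_prelim}
We list here the known results on which the proofs depend.

\subsection{Spectral invariants}
We need Viterbo's spectral invariant only for autonomous Hamiltonians, with the
sign chosen so that it is increasing.

\begin{fact}[{\cite{Vit92}; see also \cite{FGS}}]\label{fact_sigma}
There is a function $\sigma\colon C_c^\infty(\R^{2n})\to[0,\infty)$ with the
following properties.
\begin{enumerate}
\item If $H\le K$, then $\sigma(H)\le\sigma(K)$.
\item If $\{H,K\}=0$, then $\sigma(H+K)\le\sigma(H)+\sigma(K)$.
\item If the time-one map of $K\in C_c^\infty(\R^{2n})$ displaces $\supp H$ from
itself, then $\sigma(H)\le\max K-\min K$.
\item For an open set $O$ put $c(O):=\sup\{\sigma(H);\ H\in C_c^\infty(O)\}$.
Then $c$ is invariant under symplectomorphisms of $\R^{2n}$, and
\[
c(\lambda O)=\lambda^2c(O)\quad(\lambda>0),\qquad c(B(r))=c(Z(r))=\pi r^2 .
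\]
\end{enumerate}
\end{fact}
Property (2) is the triangle inequality for spectral invariants, since the flow
of $H+K$ is the composition of the two flows when $\{H,K\}=0$.

\subsection{Symplectic embeddings}
The first statement is the extension after restriction principle.

\begin{fact}[{\cite{EH}, \cite[Appendix A]{Schlenk}}]\label{fact_ext}
Let $U\subset\R^{2n}$ be bounded, convex and open, let $K\subset U$ be compact,
and let $\phi\colon U\to\R^{2n}$ be a symplectic embedding. Then some
symplectomorphism of $\R^{2n}$ agrees with $\phi$ on $K$.
\end{fact}

The second is a standard consequence of Moser's theorem \cite{Moser}.

\begin{fact}\label{fact_discs}
Let $\{\Delta_i\}$ and $\{\Delta_i'\}$ be two finite families of smooth closed
discs in an open square $\Sigma\subset\R^2$. Suppose that the discs in each
family are pairwise disjoint, and that $\Delta_i$ and $\Delta_i'$ have the same
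area. Then there is a symplectomorphism with compact support in $\Sigma$ which
maps $\Delta_i$ onto $\Delta_i'$ for every $i$.
\end{fact}

The third is not needed for Theorem~\ref{thm_main}. It serves only to pass from
the cylinder to a general convex target.

\begin{fact}[{\cite[Theorem 1]{Guth}}]\label{fact_guth}
There is a constant $C(n)$ such that the polydisc with radii
$r_1\le\dots\le r_n$ embeds symplectically into the polydisc with radii
$r_1'\le\dots\le r_n'$ whenever $C(n)r_1\le r_1'$ and
$C(n)r_1\cdots r_n\le r_1'\cdots r_n'$.
\end{fact}

\section{Settings}\label{sec_settings}
We introduce the two geometric objects of the paper. Grids are used for the
lower bound and perforated boxes for the upper bound.

\subsection{Bohr--Sommerfeld grids}
\begin{defn}
For $\ell>0$ put $\Gamma_\ell:=(\ell\Z\times\R)\cup(\R\times\ell\Z)\subset\R^2$
and
\[
S_\ell:=\{z\in\R^{2n};\ z_j\in\Gamma_\ell\text{ for all }j\}.
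\]
A \emph{grid of mesh $\ell$} is a translate of $S_\ell$. We write
$r_\ell:=3\sqrt{2n}\,\ell$.
\end{defn}

A grid is a union of piecewise linear Lagrangian tori, namely products of
boundaries of squares. The periods of $\sum y_jdx_j$ on it lie in $\ell^2\Z$. So
for $\ell^2=2\pi/k$ the $k$-th power of the prequantum line bundle has trivial
holonomy along the grid, which is the Bohr--Sommerfeld condition of level $k$.

There are $2^n$ ways to choose one coordinate from each pair $(x_j,y_j)$. Each
choice $J$ gives an orthogonal projection $\pi_J\colon\R^{2n}\to\R^n$, and
\begin{equation}\label{eq_planes}
S_\ell=\bigcup_J\pi_J^{-1}(\ell\Z^n).
\end{equation}

\begin{lem}\label{lem_crofton}
Let $v$ be uniformly distributed in $[0,\ell)^{2n}$.
\begin{enumerate}
\item For a Borel function $f\ge0$ on $\R^{2n}$, the mean of
$\int_{S_\ell+v}f\,d\Hn$ equals $(2/\ell)^n\int_{\R^{2n}}f$.
\item If a $\sigma$-compact set $A$ meets every grid of mesh $\ell$, then
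$\Hn(A)\ge(\ell/2)^n$.
\end{enumerate}
\end{lem}
\begin{proof}
Two different families of planes in \eqref{eq_planes} meet in an $\Hn$-null set.
By Fubini's theorem each family contributes $\ell^{-n}\int f$ to the mean, which
gives (1). The set $A$ meets $\pi_J^{-1}(\ell\Z^n)+v$ if and only if
$\pi_J(v)\in\pi_J(A)+\ell\Z^n$. This has probability at most
$\ell^{-n}\Hn(\pi_J(A))\le\ell^{-n}\Hn(A)$. Summing over $J$ gives
$1\le(2/\ell)^n\Hn(A)$.
\end{proof}

\subsection{Perforated boxes}
Put $\eta:=1/(8\sqrt n)$ and
\[
I:=\{t\in\R;\ \dist(t,\tfrac12+\Z)\ge\eta\},\qquad
\delta(x):=\dist\bigl(x,(\tfrac12+\Z)^n\bigr)\quad(x\in\R^n).
\]

\begin{defn}\label{def_box}
For positive integers $N_1\le\dots\le N_n$, the \emph{box} $Q$ and the
\emph{perforated box} $P$ are
\begin{align*}
Q&:=\{(x,y);\ 0\le x_j\le N_j,\ |y_j|\le1\text{ for all }j\},\\
P&:=\{(x,y)\in Q;\ x_j\in I\text{ for at least one }j\}.
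\end{align*}
\end{defn}

So $P$ is obtained from $Q$ by drilling a hole around each Lagrangian plane
$\{x=\xi\}$ with $\xi\in(\frac12+\Z)^n$. If no $x_j$ lies in $I$, then
$\delta(x)<\sqrt n\,\eta=1/8$. Hence
\begin{equation}\label{eq_inP}
Q\cap\{\delta(x)\ge1/8\}\subset P .
\end{equation}

\section{Localization to Bohr--Sommerfeld grids}\label{sec_loc}
The main result of this section is Proposition~\ref{prop_loc}. It bounds the
spectral invariant of a Hamiltonian by the capacity of a piece of a grid, up to
an error $n\ell^2$. We first show that the complement of a grid is small.

\begin{lem}\label{lem_offgrid}
If the support of $H\in C_c^\infty(\R^{2n})$ is disjoint from a grid of mesh
$\ell$, then $\sigma(H)\le n\ell^2$.
\end{lem}
\begin{proof}
Choose the origin so that the grid is $S_\ell$. By compactness there is $s>0$
such that $\max_j\dist(z_j,\Gamma_\ell)\ge s$ on $\supp H$. Take an open square
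$\Sigma$ of side $A=k\ell$, with boundary in $\Gamma_\ell$, such that
$\supp H\subset\Sigma^n$. In each of the $k^2$ components of
$\Sigma\setminus\Gamma_\ell$, choose a smooth closed disc $\Delta_i$ containing
all points of that component at distance at least $s$ from $\Gamma_\ell$. Every
point of $\supp H$ then has a coordinate $z_j$ in one of the discs.

Cut $\Sigma$ into $k^2$ open vertical strips of width $\ell^2/A$. Each strip has
area $\ell^2$, which is more than the area of $\Delta_i$. By
Fact~\ref{fact_discs} there is a symplectomorphism $\alpha$, supported in
$\Sigma$, which maps $\Delta_i$ into the $i$-th strip. The projections of the
discs $\alpha(\Delta_i)$ to the $x$-axis are disjoint compact intervals of length
less than $\ell^2/A$. So there is a smooth function $q=q(x)$ with values in
$[0,\ell^2]$ and with $q'=-A$ on these intervals. Its time-one map raises each
$\alpha(\Delta_i)$ by $A$. Therefore the time-one map of $q\circ\alpha$ moves each
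$\Delta_i$ out of $\Sigma$.

It follows that the time-one map of $\sum_j(q\circ\alpha)(z_j)$ moves $\supp H$
out of $\Sigma^n$. Multiply this Hamiltonian by a cut-off function with values in
$[0,1]$ which equals $1$ near the trajectories of $\supp H$ for times in $[0,1]$.
The product takes values in $[0,n\ell^2]$ and displaces $\supp H$, so
Fact~\ref{fact_sigma} (3) applies.
\end{proof}

\begin{prop}\label{prop_loc}
Let $S$ be a grid of mesh $\ell$ and let $H\in C_c^\infty(\R^{2n})$. If an open
set $O$ contains
\[
Y:=\{z\in S;\ \dist(z,S\cap\supp H)\le r_\ell\},
\]
then $\sigma(H)\le c(O)+n\ell^2$.
\end{prop}
\begin{proof}
Choose the origin so that $S=S_\ell$. By Lemma~\ref{lem_offgrid} we may assume
that $X:=S\cap\supp H$ is nonempty. Write $X_r$ for the closed $r$-neighborhood
of $X$, and put $r:=\sqrt{2n}\,\ell$, so that $Y=S\cap X_{3r}$. By compactness we
can fix $0<s<\ell/2$ such that the closed $\sqrt n\,s$-neighborhood $N$ of $S$
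satisfies
\begin{equation}\label{eq_choice}
N\cap\supp H\subset X_{r/4},\qquad N\cap X_{3r}\subset O .
\end{equation}

We first construct a potential which vanishes near the grid. Let
$b\colon\R\to[0,1]$ be smooth, with $b(t)=0$ if $\dist(t,\ell\Z)\le s/2$ and
$b(t)=1$ if $\dist(t,\ell\Z)\ge s$. Let $\chi\in C_c^\infty(\R^{2n})$ be
nonnegative and equal to $1$ near $X_{3r}\cup\supp H$. Put $m:=\max H\ge0$ and
\[
V:=m\chi\sum_{j=1}^n b(x_j)b(y_j).
\]
The support of $V$ is compact and disjoint from $S$. If $z\notin N$, then for
some $j$ both $x_j$ and $y_j$ are at distance more than $s$ from $\ell\Z$. Hence
\begin{equation}\label{eq_V}
V\ge m\quad\text{on }(X_{3r}\cup\supp H)\setminus N .
\end{equation}

Next we construct a function which commutes with $V$. Take a smooth function
$F_0$ with values in $[0,m]$, equal to $m$ on $X_r$ and supported in $X_{2r}$.
Let $\kappa\colon\R\to\R$ be smooth and nondecreasing, with
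$\kappa=(i+\frac12)\ell$ on $[i\ell+s/2,(i+1)\ell-s/2]$ for all $i\in\Z$. Then
$|\kappa(t)-t|\le3\ell/4$ and $b\kappa'=0$. Put
\[
F(x,y):=F_0\bigl(\kappa(x_1),\dots,\kappa(x_n),\kappa(y_1),\dots,\kappa(y_n)\bigr).
\]
Applying $\kappa$ to all coordinates moves a point by at most $3r/4$. So $F=m$ on
$X_{r/4}$ and $\supp F\subset X_{3r}$. In the expression
\[
\{F,b(x_j)b(y_j)\}
=\partial_{x_j}F\cdot b(x_j)b'(y_j)-\partial_{y_j}F\cdot b'(x_j)b(y_j),
\]
the first term contains the factor $\kappa'(x_j)b(x_j)$ and the second contains
$\kappa'(y_j)b(y_j)$. Both vanish. Since $\chi=1$ near $\supp F$, we get
$\{F,V\}=0$.

We have $H\le F+V$. Indeed $F$ and $V$ are nonnegative, $F=m$ on $N\cap\supp H$
by \eqref{eq_choice}, and $V\ge m$ on $\supp H\setminus N$ by \eqref{eq_V}. Also
by \eqref{eq_V}, we have $F-V\le0$ outside the compact subset $N\cap X_{3r}$ of
$O$. Thus $F-V$ is bounded above by a function in $C_c^\infty(O)$. Using
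Fact~\ref{fact_sigma} (1), (2) and Lemma~\ref{lem_offgrid}, we conclude that
\[
\sigma(H)\le\sigma(F+V)\le\sigma(F-V)+\sigma(2V)\le c(O)+n\ell^2 .\qedhere
\]
\end{proof}

\begin{rem}
For an open set $U$, the proposition shows that the infimum of $c(O)$ over the
open neighborhoods $O$ of $U\cap S_\ell$ tends to $c(U)$ as $\ell\to0$. Thus fine
grids carry the whole spectral capacity in the limit. Non-squeezable sets of
dimension $n$ were constructed earlier, from closed Lagrangian submanifolds, by
Swoboda and Ziltener \cite{SZ}.
\end{rem}

\section{The lower bound}\label{sec_lower}
Here we prove Theorem~\ref{thm_general} (1). The key step is an intersection
property for two grids.

\begin{prop}\label{prop_intersect}
Let $U\subset\R^{2n}$ be bounded, convex and open, and let $\ell>0$. Let
$U_0,W,W_1$ be open sets such that
\begin{equation}\label{eq_gap}
U_0+\bar B(r_\ell)\subset U,\qquad W+\bar B(r_\ell)\subset W_1,\qquad
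c(U_0)>c(W_1)+2n\ell^2 .
\end{equation}
Then for every symplectic embedding $\phi\colon U\to\R^{2n}$ and any two grids
$S,S'$ of mesh $\ell$, we have
\[
\phi\bigl(S\cap E_W(\phi)\bigr)\cap S'\ne\emptyset .
\]
\end{prop}
\begin{proof}
Consider the open set $O':=W\cup(\R^{2n}\setminus S')$. If
$H'\in C_c^\infty(O')$, then $S'\cap\supp H'\subset W$. So
Proposition~\ref{prop_loc} applies to $S'$, $H'$ and $W_1$, and it gives
\[
c(O')\le c(W_1)+n\ell^2 .
\]

Suppose that the assertion fails, which means that $\phi(S\cap U)\subset O'$. Let
$H\in C_c^\infty(U_0)$, and let $Y$ be the set associated with $S$ and $H$ in
Proposition~\ref{prop_loc}. It is a compact subset of $S\cap U$. By
Fact~\ref{fact_ext}, some symplectomorphism $\Phi$ of $\R^{2n}$ agrees with
$\phi$ on $Y$. Then $Y\subset\Phi^{-1}(O')$, and therefore
\[
\sigma(H)\le c(\Phi^{-1}(O'))+n\ell^2=c(O')+n\ell^2\le c(W_1)+2n\ell^2 .
\]
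Taking the supremum over $H$ contradicts \eqref{eq_gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_general} (1)]
After translating $U$ and $W$ separately, we may assume that both contain $B(d)$
for some $d>0$. Choose $0<\epsilon<1$ with
$(1+\epsilon)^2c(W)<(1-\epsilon)^2c(U)$, and put $U_0:=(1-\epsilon)U$ and
$W_1:=(1+\epsilon)W$. By convexity, the two inclusions in \eqref{eq_gap} hold when
$r_\ell<\epsilon d$. So \eqref{eq_gap} holds for some $\ell>0$ which depends only
on $U$ and $W$.

Let $\phi$ be a symplectic embedding of $U$ and write $E=E_W(\phi)$. For every
grid $S$ of mesh $\ell$, the $\sigma$-compact set $\phi(S\cap E)$ meets all grids
of mesh $\ell$, by Proposition~\ref{prop_intersect}. The area formula and
Lemma~\ref{lem_crofton} (2) give
\[
\int_{S\cap E}|d\phi|^n\,d\Hn\ \ge\ \Hn(\phi(S\cap E))\ \ge\ (\ell/2)^n .
\]
Averaging over $S$ by Lemma~\ref{lem_crofton} (1), we obtain
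\[
\int_E|d\phi|^n\ \ge\ (\ell/2)^{2n}.
\]

For $U=B(R)$ and $W=Z(1)$, put $r:=(R-1)/3$ and $\ell:=r/(3\sqrt{2n})$, so that
$r_\ell=r$. Take $U_0=B(R-r)$ and $W_1=Z(1+r)$. Then
\[
c(U_0)-c(W_1)=\pi r(R+1)>r^2/9=2n\ell^2 .
\]
So \eqref{eq_gap} holds, and $(\ell/2)^{2n}=((R-1)^2/648n)^n$.
\end{proof}

\section{Analysis of the model box}\label{sec_model}
This section contains the two steps of our construction. In
Subsection~\ref{subsec_squeeze} we squeeze the perforated box into a cylinder
whose size is independent of $N_1,\dots,N_n$. In Subsection~\ref{subsec_holes} we
map a box with holes of radius $\rho$ into the perforated box, with sharp control
of the derivative.

\subsection{Squeezing the perforated box}\label{subsec_squeeze}
\begin{prop}\label{prop_squeeze}
For $n\ge2$ there is a constant $M=M(n)$ with the following property. For any
positive integers $N_1\le\dots\le N_n$, there is a symplectomorphism $\Psi$ of
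$\R^{2n}$ which maps $P$ into the box $\Pi$ defined by
\begin{gather*}
|x_1|\le MN_1N_n,\qquad |x_j|\le MN_j\quad(1<j<n),\qquad |x_n|\le M,\\
|y_j|\le M\quad(1\le j\le n).
\end{gather*}
\end{prop}
\begin{proof}
Write points of $\R^{2n}$ as $(w,x_n,y_n)$ with $w=(x',y')\in\R^{2n-2}$. We will
treat $x_n$ as a time variable. Fix the following smooth functions, which depend
only on $n$.
\begin{itemize}
\item A function $f(y')$, compactly supported in $(-2,2)^{n-1}$, with $f(y')=y_1$
near $[-1,1]^{n-1}$.
\item A $1$-periodic function $g$ with $g'=-4$ on $I$. It exists because the image
of $I$ in $\R/\Z$ is a proper closed arc. Put $G(x'):=\sum_{j<n}g(x_j)$.
\item A function $\gamma\colon[0,1]\to[0,1]$, supported in
$\{|t-\frac12|<\eta\}$, with $\gamma=1$ on $\{|t-\frac12|\le\eta/2\}$.
\item A function $\beta\colon[0,1]\to[0,1]$ with $\beta=0$ for
$t\le\frac12-\frac\eta2$ and $\beta=1$ for $t\ge\frac12+\frac\eta2$.
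\end{itemize}
Put $a:=N_1$. Regard $f$ and $G$ as functions of $w$. The Hamiltonian flows of
$af$ and $G$ on $\R^{2n-2}$ are
\[
\psi^u(x',y')=(x'+ua\nabla f(y'),\,y'),\qquad
\tau^u(x',y')=(x',\,y'-u\nabla G(x')).
\]
Let $T$ be the translation by $a$ in the direction of $x_1$. It commutes with
$\psi^u$, and $\psi^k=T^k$ on $\R^{n-1}\times[-1,1]^{n-1}$ for all $k\in\Z$.

For $t\in[0,1]$ put $\theta_t:=\psi^{\beta(t)}\circ\tau^{\gamma(t)}$. This isotopy
is generated by
\[
H_t=\beta'(t)\,af+\gamma'(t)\,G\circ\psi^{-\beta(t)} .
\]
It equals the identity near $t=0$ and $\psi^1$ near $t=1$. Hence the formulas
\[
\theta_{k+t}:=T^k\circ\theta_t\circ T^{-k}\circ\psi^k,\qquad
H_{k+t}:=H_t\circ T^{-k}\qquad(k\in\Z,\ t\in[0,1])
\]
extend the isotopy and its Hamiltonian smoothly to all real times. Define a
diffeomorphism of $\R^{2n}$ by
\[
\Theta(w,x_n,y_n):=\bigl(\theta_{x_n}(w),\ x_n,\ y_n-K(w,x_n)\bigr),\qquad
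K(w,x_n):=H_{x_n}(\theta_{x_n}(w)).
\]
Let $\omega'$ be the symplectic form of $\R^{2n-2}$. Then
$\Theta^*\omega'=\omega'+dx_n\wedge dK$ and
$\Theta^*(dx_n\wedge dy_n)=dx_n\wedge dy_n-dx_n\wedge dK$. So $\Theta$ is
symplectic.

Let $(w,x_n,y_n)\in P$, and write $x_n=k+t$ with $k\in\Z$ and $t\in[0,1]$. Since
$y'\in[-1,1]^{n-1}$, we have $T^{-k}\psi^k(w)=w$. As $f$ is invariant under
$\psi^u$ and $G$ is invariant under $\tau^u$, it follows that
\begin{equation}\label{eq_track}
\theta_{x_n}(w)=T^k\theta_t(w),\qquad
K(w,x_n)=\beta'(t)\,af(\tau^{\gamma(t)}w)+\gamma'(t)G(w).
\end{equation}
The first term of $K$, which is the only one involving $a$, vanishes on $P$. To
see this, suppose that $\beta'(t)\ne0$. Then $\gamma(t)=1$ and $x_n\notin I$. By
the definition of $P$, there is $j<n$ with $x_j\in I$. The $y_j$-coordinate of
$\tau^1(w)$ is then $y_j+4\ge3$, so $f(\tau^1w)=0$.

The map $\theta_t$ changes each $x$-coordinate by at most $a\|\nabla f\|_\infty$
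and each $y$-coordinate by at most $\|g'\|_\infty$. Put
\[
M_0:=1+\|\nabla f\|_\infty+\|g'\|_\infty+\|\gamma'\|_\infty\|G\|_\infty ,
\]
and let $(\tilde x,\tilde y):=\Theta(w,x_n,y_n)$. Using \eqref{eq_track} together
with $|x_1-at|\le a$ and $a\le N_j$, we obtain
\begin{gather*}
|\tilde x_1-a\tilde x_n|\le M_0a,\qquad
|\tilde x_j|\le M_0N_j\quad(1<j<n),\qquad 0\le\tilde x_n\le N_n,\\
|\tilde y_j|\le M_0\quad(1\le j\le n).
\end{gather*}
In particular $|\tilde x_1|\le2M_0N_1N_n$.

Finally, consider the linear map which replaces $\tilde x_n$ by
$\tilde x_n-\tilde x_1/a$ and $\tilde y_1$ by $\tilde y_1+\tilde y_n/a$, and keeps
the other coordinates. It is symplectic. Let $\Psi$ be $\Theta$ followed by this
map. Then $\Psi(P)\subset\Pi$ with $M=2M_0$.
\end{proof}

\subsection{Opening the holes}\label{subsec_holes}
\begin{prop}\label{prop_holes}
There are constants $0<\nu\le1$ and $C$, depending only on $n$, and
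symplectomorphisms $\hat h_\rho$ of $\R^{2n}$, $0<\rho\le1$, with the following
properties. For $Q$ and $P$ as in Definition~\ref{def_box}, put
$Q_\nu:=Q\cap\{|y_j|\le\nu\text{ for all }j\}$.
\begin{enumerate}
\item $\hat h_\rho(Q_\nu)\subset Q$ and
$\hat h_\rho(Q_\nu\cap\{\delta(x)\ge\rho\})\subset P$.
\item $|d\hat h_\rho(x,y)|\le C/\max\{\rho,\delta(x)\}$ on $Q_\nu$.
\item As $\rho\to0$, both $\hat h_\rho$ and $d\hat h_\rho$ converge pointwise on
$\{\delta(x)>0\}$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a smooth nondecreasing function $\zeta$ on $[0,\infty)$ which vanishes exactly
on $[0,1/8]$ and equals $1$ on $[1/4,\infty)$. For $0\le\rho\le1$ put
$\zeta_\rho:=\rho+(1-\rho)\zeta$. Define $h_\rho\colon\R^n\to\R^n$ by
\[
h_\rho(u):=\xi+\zeta_\rho(|u-\xi|)(u-\xi)\qquad
\text{if }|u-\xi|\le\tfrac14\text{ with }\xi\in(\tfrac12+\Z)^n,
\]
and by $h_\rho(u):=u$ elsewhere. This map is smooth in $(\rho,u)$. Its first and
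second derivatives are bounded by a constant depending only on $n$.

The matrix $dh_\rho(u)$ is symmetric. Its eigenvalues are $\zeta_\rho(s)$ and
$\zeta_\rho(s)+s\zeta_\rho'(s)$, where $s=\delta(u)$. For $\rho>0$ the function
$s\zeta_\rho(s)$ is strictly increasing, so $h_\rho$ is a diffeomorphism. It
preserves every unit cube with integer vertices. If $x=h_\rho(u)$, then
\begin{equation}\label{eq_delta}
\delta(x)=\zeta_\rho(\delta(u))\,\delta(u).
\end{equation}
Since $\zeta_\rho\ge\rho$ and $\delta(u)\le\sqrt n$, this gives
\begin{equation}\label{eq_inverse}
|dh_\rho(u)^{-1}|=\frac1{\zeta_\rho(\delta(u))}
\le\frac{\sqrt n}{\max\{\rho,\delta(x)\}} .
\end{equation}

Let $\hat h_\rho$ be the cotangent lift of $h_\rho^{-1}$, that is,
\[
\hat h_\rho(x,y):=\bigl(u,\ {}^t\!dh_\rho(u)\,y\bigr),\qquad u=h_\rho^{-1}(x).
\]
It preserves $\sum y_jdx_j$, so it is symplectic. Because $dh_\rho$ is uniformly
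bounded, we can choose $\nu$ such that $\hat h_\rho(Q_\nu)\subset Q$ for all
$\rho$. If $\delta(u)\le1/8$, then $\delta(x)\le\rho/8$ by \eqref{eq_delta}. Hence
$\delta(x)\ge\rho$ implies $\delta(u)>1/8$, and (1) follows from \eqref{eq_inP}.

By the chain rule,
\[
|d\hat h_\rho(x,y)|\le
\bigl(1+|y|\,|d^2h_\rho(u)|\bigr)\,|dh_\rho(u)^{-1}|+|dh_\rho(u)| .
\]
Since $\max\{\rho,\delta(x)\}\le\sqrt n$, this and \eqref{eq_inverse} give (2).
The map $h_0$ is a diffeomorphism from $\{\delta>1/8\}$ onto $\{\delta>0\}$. By
the implicit function theorem, $h_\rho^{-1}(x)$ is therefore smooth in $(\rho,x)$
up to $\rho=0$ on the set $\{\delta(x)>0\}$. This proves (3).
\end{proof}

\section{The upper bound}\label{sec_upper}
We now rescale the maps of Section~\ref{sec_model} and deduce the main theorems.

\begin{proof}[Proof of Theorem~\ref{thm_general} (2)]
In this proof $C_n$ denotes constants which depend only on $n$. By John's theorem,
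a bounded convex open set lies between two ellipsoids whose volumes differ by the
factor $(2n)^{2n}$. An ellipsoid is an affine symplectic image of a set
$\{\sum|z_j|^2/r_j^2<1\}$, and this set lies between the polydiscs with radii
$r_j/\sqrt n$ and $r_j$. In particular, $U$ lies in an affine symplectic image of
a product of squares $\prod_j[-r_j,r_j]^2$ with
\[
r_1\le\dots\le r_n,\qquad r_1^2\cdots r_n^2\le C_n\vol U .
\]

For $\epsilon>0$ put $N_j:=\lceil2r_j^2/(\nu\epsilon^2)\rceil$, and let
$Q_\nu,Q,P,\Pi$ and $\Psi$ be as in Section~\ref{sec_model}. The rectangle
$[0,N_j]\times[-\nu,\nu]$ has area at least $4r_j^2/\epsilon^2$. So there is an
affine symplectic map $A$ with $A(\epsilon^{-1}U)\subset Q_\nu$.

We claim that for small $\epsilon$ there is a symplectomorphism $\Xi$ of $\R^{2n}$
with $\Xi(\epsilon\Pi)\subset W$. If $W=Z(1)$, the identity will do as soon as
$2M^2\epsilon^2<1$. In general, the interior of $2\epsilon\Pi$ is a product of
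open rectangles, so it is symplectomorphic to a polydisc. Its smallest factor has
area $16M^2\epsilon^2$, and for small $\epsilon$ its volume is
\[
(4M\epsilon)^{2n}N_1\cdots N_n\le C_n\vol U .
\]
On the other hand, $W$ contains a bounded convex open set of volume at least
$\frac12\Lambda_n\vol U$. So it contains a symplectically embedded polydisc,
independent of $\epsilon$, of volume at least $C_n^{-1}\Lambda_n\vol U$. If
$\Lambda_n$ is large enough in terms of $n$, the second hypothesis of
Fact~\ref{fact_guth} holds for these two polydiscs. The first holds for small
$\epsilon$. Thus the interior of $2\epsilon\Pi$ embeds symplectically into $W$,
and Fact~\ref{fact_ext} gives the claim.

Fix such $\epsilon$ and $\Xi$, and define
\[
\phi_\rho(z):=\Xi\Bigl(\epsilon\,\bigl(\Psi\circ\hat h_\rho\circ A\bigr)(\epsilon^{-1}z)\Bigr)
\qquad(z\in U).
\]
This is the restriction of a symplectomorphism of $\R^{2n}$. Let $\hat\delta(z)$
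be the value of $\delta$ at the $x$-component of $A(\epsilon^{-1}z)$. From now on,
constants may depend on everything except $\rho$. The zero set of $\hat\delta$ in
$U$ lies in finitely many planes of codimension $n$, and
\begin{equation}\label{eq_tube}
\vol\{z\in U;\ \hat\delta(z)<s\}\le Cs^n\qquad(s>0).
\end{equation}

If $\hat\delta(z)\ge\rho$, then $\phi_\rho(z)$ lies in the compact subset
$\Xi(\epsilon\Pi)$ of $W$, by Proposition~\ref{prop_holes} (1) and
Proposition~\ref{prop_squeeze}. Hence $\vol E_W(\phi_\rho)\le C\rho^n$.

The maps $\Psi$ and $\Xi$ do not depend on $\rho$, and they are evaluated only on
the compact sets $Q$ and $\epsilon\Psi(Q)$. So Proposition~\ref{prop_holes} (2)
gives
\begin{equation}\label{eq_derivative}
|\phi_\rho|\le C,\qquad |d\phi_\rho|\le\frac{C}{\max\{\rho,\hat\delta\}}
\qquad\text{on }U.
\end{equation}
This is the required bound for $p=\infty$. For $n<p<\infty$, a dyadic
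decomposition and \eqref{eq_tube} give
\[
\int_U|d\phi_\rho|^p\le C_p\sum_{i\ge0}(2^i\rho)^{n-p}\le C_p'\,\rho^{\,n-p}.
\]

For $p<n$, the function $1/\hat\delta$ lies in $L^p(U)$ by \eqref{eq_tube}. By
\eqref{eq_derivative}, Proposition~\ref{prop_holes} (3) and dominated convergence,
$\phi_\rho$ converges in $W^{1,p}(U)$ as $\rho\to0$. The limit takes values in
$\Xi(\epsilon\Pi)\subset W$ wherever $\hat\delta>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Both parts of Theorem~\ref{thm_general} apply to $U=B(R)$ and $W=Z(1)$. Since the
ball is convex, the Lipschitz constant of an embedding is $\|d\phi\|_{L^\infty}$.
The lower bound is then immediate from \eqref{eq_energy}. For $L\ge C_\infty$, the
upper bound follows by taking $\phi_\rho$ with $\rho=C_\infty/L$. For
$1\le L\le C_\infty$ we use the identity map and enlarge $C$.
\end{proof}

Theorem~\ref{thm_general} also answers the corresponding questions for Sobolev
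norms.

\begin{thm}\label{thm_sobolev}
Let $U$ and $W$ satisfy the hypotheses of both parts of
Theorem~\ref{thm_general}, for example $U=B(R)$ and $W=Z(1)$ with $R>1$.
\begin{enumerate}
\item Let $n<p<\infty$. For large $L$, the infimum of $\vol E_W(\phi)$ over the
symplectic embeddings $\phi$ of $U$ with $\|d\phi\|_{L^p(U)}\le L$ lies between
two positive constant multiples of $L^{-np/(p-n)}$.
\item Let $1\le p<\infty$. Some sequence of symplectic embeddings of $U$ converges
strongly in $W^{1,p}(U)$ to a map with values in $W$ almost everywhere if and only
if $p<n$.
\end{enumerate}
\end{thm}
\begin{proof}
By \eqref{eq_energy} and H\"older's inequality,
$\epsilon_0\le L^n(\vol E_W(\phi))^{1-n/p}$. This is the lower bound in (1). The
upper bound is given by $\phi_\rho$ with $C_p\rho^{n/p-1}=L$.

For $p<n$, the sequence in (2) is provided by Theorem~\ref{thm_general} (2).
Suppose that such a sequence $\phi_i$ exists for some $p\ge n$. It then converges
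in $W^{1,n}(U)$, so the functions $|d\phi_i|^n$ are uniformly integrable. Dilate
$W$ slightly about one of its points, to get a convex open set $W'$ with
$c(W')<c(U)$ which contains $W+B(d)$ for some $d>0$. Since $\phi_i$ converges in
measure, $\vol E_{W'}(\phi_i)\to0$. Hence
$\int_{E_{W'}(\phi_i)}|d\phi_i|^n\to0$, which contradicts \eqref{eq_energy} for
the pair $U,W'$.
\end{proof}

\begin{rem}
Theorem~\ref{thm_general} (2) is a quantitative form of Katok's lemma
\cite{Katok}, with the optimal rate but a stronger hypothesis on the volumes. We
do not know whether $\vol W>\vol U$ already suffices for the rate $L^{-n}$. We
have also not determined the optimal dependence on $R$ in
Theorem~\ref{thm_main}, or whether non-squeezing passes to weak limits at the
critical exponent $p=n$.
\end{rem}

\end{document}
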